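\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Riesz}{Cap}

\title[A Wiener test for tree-indexed walks]{Recurrence and transience of random walks indexed by arbitrary trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
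We characterize the trees $T$ for which the $T$-indexed random walk on $\Z^d$ is recurrent. The tree may have leaves and unbounded degrees. The criterion is a Wiener test for an explicit capacity, whose recursive definition combines the series and parallel laws with a chaining term. The test applies to every reversible chain with $d$-dimensional Gaussian heat kernel bounds. Hence, simultaneously for all trees, the type is the same on $\Z^d$, on supercritical percolation clusters, in finite range dependent random conductances with enough moments, and on groups with growth of degree $d$. The proof rests on two-sided bounds for hitting probabilities, which for $d\ge3$ also give the order of the expected range of the walk indexed by any finite tree.
\end{abstract}

\maketitle

\section{Introduction}

We determine for which infinite trees the tree-indexed random walk on $\Z^d$ returns infinitely often to its starting point, and we show that the answer is unchanged in a large class of random media. The study of walks indexed by a fixed tree goes back to Benjamini and Peres \cite{BP94,BP94b}, who related their behaviour to the growth and the dimension of the tree. Their results do not cover the critical Bienaym\'e--Galton--Watson (BGW) tree conditioned to survive. Benjamini and Curien \cite{BC12} proved that this tree is recurrent exactly when $d\le4$, see also \cite{LGL16}. Legrand, Sabot and Schapira \cite{LSS24} extended that theorem to random conductances, and Aurillard \cite{Aur26} recently studied stable offspring laws on $\Z^d$. To our knowledge no criterion valid for all trees was available, even for the simple random walk. Nor was it known that the type of a general tree is independent of the step distribution.

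\subsection{Statement of the results}
Trees are rooted and locally finite, and $|u|$ is the generation of a vertex $u$. A \emph{network} is a connected, locally finite graph (loops are allowed) with vertex set $V$, a base vertex $o$, and conductances $\omega_{x,y}=\omega_{y,x}>0$ on its edges. Put
\[
\pi(x)=\sum_y\omega_{x,y},\qquad P(x,y)=\frac{\omega_{x,y}}{\pi(x)},\qquad p_n(x,y)=\frac{P^n(x,y)}{\pi(y)} .
\]
We write $\dist$ for the graph distance and $|x|=\dist(o,x)$. Let $V_0$ be the set of vertices joined to $o$ by a path of even length.

The \emph{$T$-walk} $(S_u)_{u\in T}$ starts at $x$ under $\bP_x$, and the children of each vertex make independent steps with kernel $P$ from the position of their parent. It is \emph{recurrent} if $\bP_o$-a.s.\ every vertex of $V$ is visited infinitely often, and \emph{transient} if $\bP_o$-a.s.\ none is. An infinite tree contains a ray, so it is recurrent whenever $P$ is. We therefore fix a real number $d>2$.

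\begin{assumption}[Gaussian bounds]\label{ass}
There are $\Gamma,n_0\ge1$ such that for all $n\ge n_0$,
\begin{align}
\pi(\{y:\dist(x,y)\le\sqrt n\})&\le\Gamma n^{d/2}&&\text{if }|x|\le n^2,\tag{V}\\
p_n(x,y)&\le\Gamma n^{-d/2}e^{-\dist(x,y)^2/(\Gamma n)}&&\text{if }|x|\le n^2,\tag{U}\\
p_n(x,y)&\ge\Gamma^{-1}n^{-d/2}e^{-\Gamma\dist(x,y)^2/n}&&\text{if }|x|,|y|\le n/\Gamma,\tag{L}
\end{align}
where (L) is required only for $n$ even and $x,y\in V_0$.
\end{assumption}

\begin{proposition}\label{prop:ex}
Let $d\ge3$ be an integer. Assumption~\ref{ass} holds for:

$(i)$ symmetric, finitely supported, irreducible random walks on groups with polynomial growth of degree $d$;

$(ii)$ conductances on $\Z^d$ bounded away from $0$ and $\infty$;

$(iii)$ almost every infinite cluster of supercritical bond percolation on $\Z^d$;

$(iv)$ almost every realization of stationary conductances on $\Z^d$ with a finite range of dependence such that $\omega_{x,y},\omega_{x,y}^{-1}\in L^p$, where $p=p(d)<\infty$.
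\end{proposition}

The criterion is expressed through a dyadic decomposition of the tree.

\begin{definition}[Cells]
Let $j,k\ge1$ and $t=2^j$, and let $a$ be a vertex of generation $(k-1)t$. The set $Q$ of descendants $u$ of $a$ with $kt\le|u|<(k+1)t$, if nonempty, is the \emph{cell of order $j$ with anchor} $a_Q=a$. We put $t_Q=t$ and $v_Q=t^{d/2}$. A cell of order $j\ge2$ is a disjoint union of cells of order $j-1$, called its \emph{subcells}.
\end{definition}

\begin{definition}[Capacity]\label{def:cap}
Cells of order $1$ have $\cC(Q)=1$. Let $Q$ have order $j\ge2$, write $t=t_Q$ and $v=v_Q$, and let $M$ be the sum of $\cC(Q')$ over its subcells. For a nonempty family $\cA$ of subcells put
\[
\sigma(\cA)=(2d)^{-d}\sum_{Q'\in\cA}\min\Big\{1,\frac{\cC(Q')}{v}\Big\},\qquad
g(\cA)=\min\Big\{t,\sqrt{t\log_+\sigma(\cA)}\Big\}.
\]
Then
\begin{equation}\label{eq:rec}
\cC(Q)=\max\bigg\{\Big(\frac1M+\frac1v\Big)^{-1},\ \max_{\cA}\Big(\min_{Q'\in\cA}\cC(Q')^{1/d}+g(\cA)\Big)^d\bigg\}.
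\end{equation}
We also set $R(Q)=\cC(Q)^{1/d}$ and $\rho(Q)=\min\{1,\cC(Q)/v_Q\}$.
\end{definition}

One should read $\cC(Q)$ as the volume covered by the walk on $Q$. The first term of \eqref{eq:rec} puts the subcells in parallel, and then in series with a conductance $v$. It accounts for overlaps while the range is sparse. The second term says that when many subcells each cover a ball, some of them make a large deviation, and the covered radius grows by $g$.

The set $W_j=\{u:2^j\le|u|<2^{j+1}\}$ is the cell of order $j$ anchored at the root. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{ass} holds, and let $T$ be any infinite tree. The $T$-walk is recurrent if
\begin{equation}\label{eq:wiener}
\sum_{j\ge1}2^{-jd/2}\,\cC(W_j)=\infty,
\end{equation}
and it is transient otherwise.
\end{theorem}

The series depends only on $T$ and $d$. Thus \emph{every tree has the same type on all the networks of Proposition~\ref{prop:ex}}. The exceptional null sets in $(iii)$ and $(iv)$ do not depend on the tree. For the critical BGW tree conditioned to survive, this reduces the problem in the conductances $(iv)$ to the homogeneous one, whatever the offspring law.

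Theorem~\ref{thm:main} comes from a finite-scale estimate. For $x\in V_0$, let $H_Q(x)$ be the probability that $S_u=o$ for some $u\in Q$, when $a_Q$ is placed at $x$.

\begin{theorem}\label{thm:hit}
Under Assumption~\ref{ass} there is $\eta>0$ such that, for every tree, every cell $Q$ and every $x\in V_0$ with $|x|\le\eta\sqrt{t_Q}$,
\[
H_Q(x)\asymp\rho(Q),\qquad\sum_{y\in V_0}\pi(y)H_Q(y)\asymp\cC(Q).
\]
The implied constants depend only on the network and on $d$.
\end{theorem}

\begin{corollary}\label{cor}
$(i)$ Let $T$ be a finite tree of height less than $2^j$, $j\ge1$. Attach a path of length $2^j$ above its root, so that $T$ becomes a cell $Q$ of order $j$. For each walk in Proposition~\ref{prop:ex}$(i)$, the expected number of sites visited by the $T$-walk is $\asymp\cC(Q)$, uniformly in $T$.

$(ii)$ Let $T$ be a random tree, and let $f$ be regularly varying with negative index. Suppose that on one network satisfying Assumption~\ref{ass}, the probability of visiting $o$ from $x$, averaged over $T$, is $\asymp f(|x|)$ as $x\to\infty$ in $V_0$. Then the same holds on every such network with the same $d$.
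\end{corollary}

For an unconditioned critical BGW tree with finite variance on $\Z^d$, one has $f(r)=r^{-2}$, $r^{-2}/\log r$ and $r^{2-d}$ for $d=3$, $d=4$ and $d\ge5$ respectively \cite{LGL15,Zhu1,Zhu3}. Part $(ii)$ transfers these orders to random conductances, in quenched form. The upper bounds for $d=3,4$ were left open in \cite{LSS24}.

\subsection{Some comments and open questions}
\emph{The second moment method.} A weighted count of the visits to $o$ leads to the Riesz capacity
\[
\Riesz(Q)=\Big(\min_\mu\sum_{u,u'\in Q}\mu(u)\mu(u')\,(1+\dist(u,u'))^{-d/2}\Big)^{-1},
\]
where $\mu$ runs over probability measures on $Q$. This gives the right criterion for doubling trees, but not in general.

\begin{proposition}\label{prop:riesz}
$(i)$ If the number of subcells of a cell is bounded over $T$, then $\cC(Q)\asymp\Riesz(Q)$.

$(ii)$ There is a bounded degree tree satisfying \eqref{eq:wiener} for which $\sum_j2^{-jd/2}\Riesz(W_j)<\infty$.
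\end{proposition}

\emph{Origin of the ideas.} The use of flows and series--parallel recursions to estimate probabilities on trees is due to Lyons \cite{Lyo92}. The comparison of Riesz and dyadic energies in Lemma~\ref{lem:flow} adapts an argument of Pemantle and Peres \cite{PP95}. The second term of \eqref{eq:rec} is an iterated Sudakov minoration, modelled on the majorizing measure theory of Fernique and Talagrand \cite{Tal}. The difficulty here is that the two mechanisms feed into each other, and that no constant factor may be lost from one scale to the next.

\emph{Weaker assumptions on the environment.} For the conditioned BGW tree, \cite{LSS24} proves transience in $d\ge5$ for more general environments than ours and treats a trap model. Its authors also expect a first moment to suffice for recurrence in $d\le4$. We do not address these cases. We do not know the best $p$ in Proposition~\ref{prop:ex}$(iv)$, nor which trees change type in the environments of \cite{BBHK08}, where (U) fails.

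\subsubsection*{Outline of the paper} Section~\ref{sec:est} collects estimates on the heat kernel and on the recursion \eqref{eq:rec}. Theorem~\ref{thm:hit} is proved in Section~\ref{sec:hit}. Section~\ref{sec:rec} contains the proofs of Theorem~\ref{thm:main}, Corollary~\ref{cor} and Proposition~\ref{prop:riesz}. Proposition~\ref{prop:ex} is proved in Appendix~\ref{app}.

\subsubsection*{Notation} The constants $c,C>0$ may change from line to line and never depend on the tree. We write $(X_n)$ for the ordinary walk and $P_x$ for its law, and $\cF_n=\sigma(S_u:|u|\le n)$. When a cell $Q$ is under discussion, $t,v,M$ are as in Definition~\ref{def:cap} and $Q'$ denotes a subcell. A cell is \emph{inside} $Q$ if it is obtained from $Q$ by taking subcells zero or more times.

\section{Heat kernel and capacity estimates}\label{sec:est}

\subsection{The ordinary walk}
Put $\eta=1/(4\Gamma n_0)$, $B(r)=\{x\in V_0:|x|\le r\}$ and $B_t=B(\eta\sqrt t)$.

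\begin{lemma}\label{lem:hk}
Fix $r_0\ge0$.

$(a)$ One has $\pi(B(r))\asymp(1+r)^d$ for $r\ge0$.

$(b)$ If $n\ge1$ and $|x|\le4n+r_0$, then $\sup_yp_n(x,y)\le Cn^{-d/2}$, and $P_x(\dist(x,X_n)\ge s)\le Ce^{-cs^2/n}$ for all $s\ge0$.

$(c)$ If $t\ge2$, $n\in[t/4,2t]$ is even and $x,y\in B_t$, then $p_n(x,y)\ge ct^{-d/2}$.

$(d)$ If $n\ge2$ is even, $r\ge\eta\sqrt n/2$ and $x\in B(\eta n)$, then $P_x(X_n\in B(r))\ge c\,e^{-C(|x|-r)_+^2/n}$.
\end{lemma}

\begin{proof}
Summing (U) over dyadic annuli with the help of (V) gives the tail bound in $(b)$ for $n\ge n_0$ and $|x|\le n^2$. This and (U) prove $(b)$ except for finitely many pairs $(n,x)$, which only affect $C$.

Let $r$ be large and $|z|\le r^3$. Choose $n$ close to a small multiple of $r^2$, with the parity for which $X_n\in V_0$ under $P_z$. Then $P_z(\dist(z,X_n)\le r)\ge1/2$, so (U) gives
\begin{equation}\label{eq:vol}
\pi(\{y\in V_0:\dist(z,y)\le r\})\ge cr^d .
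\end{equation}
Together with (V), this proves $(a)$.

For $n<n_0$ one has $B(4\eta n)=\{o\}$. Hence (L) holds, with another constant, for all even $n\ge2$ and $x,y\in B(4\eta n)$. This gives $(c)$, and also $(d)$ for bounded $n$. For large $n$, put $r_1=\eta\sqrt n/4$ and take $z$ on a geodesic from $o$ to $x$ with $|z|=\min\{|x|,\lfloor r-r_1\rfloor\}$. The points of $V_0$ within distance $r_1$ of $z$ lie in $B(r)$, and within distance $(|x|-r)_++2r_1+1$ of $x$. Summing (L) over them and using \eqref{eq:vol} yields $(d)$.
\end{proof}

\subsection{The recursion}
Every anchor has even generation. The anchor of a subcell of $Q$ lies $t/2$ or $t$ generations below $a_Q$. The anchor of any cell strictly inside $Q$ lies between $t/2$ and $2t$ generations below $a_Q$. If $Q$ has order $j$, the cells of order $j-\ell$ inside $Q$ split into at most $2^\ell$ \emph{layers}, according to the generation of their anchors.

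\begin{lemma}\label{lem:rec}
Let $Q$ have order at least $2$.

$(i)$ One has $1\le\cC(Q')\le\cC(Q)\le M$ and $R(Q)\le2t$.

$(ii)$ Either $\cC(Q)=(1/M+1/v)^{-1}$, or $\cC(Q)=\cC(Q')$ for some subcell, or $\cC(Q)\le M/2$.

$(iii)$ If $\rho(Q)\le1/2$, then $M\le2\,\cC(Q)$.

$(iv)$ Some family $\cA_Q$ of subcells in a single layer satisfies $\rho(Q)/2\le\sum_{Q'\in\cA_Q}\rho(Q')\le2$.
\end{lemma}

\begin{proof}
Singletons in \eqref{eq:rec} give $\cC(Q)\ge\cC(Q')$, and $R(Q)\le2t$ follows by induction from $g\le t$. Suppose that $g(\cA)>0$. Then $\cA$ has more than $(2d)^d$ members, so $\min_\cA R\le M^{1/d}/(2d)$. Since $\log\sigma\le\frac d2\sigma^{2/d}$ and $\sigma(\cA)\le(2d)^{-d}M/v$, we also have $g(\cA)\le\sqrt{d/2}\,M^{1/d}/(2d)$. As $1+\sqrt{d/2}\le d$, this gives $(\min_\cA R+g(\cA))^d\le2^{-d}M$. This proves $(ii)$ and completes $(i)$.

If $\rho(Q)\le1/2$, then $(1/M+1/v)^{-1}\le v/2$, so $M\le v$ and $(iii)$ follows. Finally, $\cC(Q)\le M$ implies $\rho(Q)\le\sum_{Q'}\rho(Q')$. For $(iv)$, take the heavier layer and add its cells one by one, stopping if the sum exceeds $1$.
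\end{proof}

Given $K\ge1$, call a cell $Q$ \emph{full} if $R(Q)\ge6K\sqrt{t_Q}$, and \emph{terminal} if it is full or has order $1$. For two cells put $\Delta(F,F')=\max\{t_F,t_{F'},\dist(a_F,a_{F'})\}$.

\begin{lemma}\label{lem:flow}
If $Q$ is not terminal, there is a probability measure $\mu$ on the terminal cells strictly inside $Q$ such that, with $C=C(d)$,
\[
\sum_{F,F'}\mu(F)\mu(F')\,\Delta(F,F')^{-d/2}\le\frac{CK^d}{\cC(Q)} .
\]
\end{lemma}

\begin{proof}
Start a unit mass at $Q$ and let it flow down until it reaches terminal cells. At a nonterminal cell $G$, if $\cC(G)=\cC(G')$ for some subcell $G'$, pass all the mass to one such subcell. Otherwise split it among the subcells in proportion to their capacities. Let $\mu(G)$ be the mass that reaches $G$, and set
\[
\cE(G)=\mu(G)^{-2}\sum_{G''\text{ inside }G}\frac{\mu(G'')^2}{v_{G''}}\qquad\text{when }\mu(G)>0.
\]
Put $A=(6K)^d$ and $A'=2^{d/2+1}A$. We claim that $\cE(G)+1/v_G\le A'/\cC(G)$.

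If $G$ is terminal, its parent is not, so $\cC(G)\le2^{d/2}Av_G$ and the claim holds. If the mass is passed to $G'$, then $\cE(G)+1/v_G=\cE(G')+2/v_G\le\cE(G')+1/v_{G'}$, and we conclude by induction. If the mass is split, Lemma~\ref{lem:rec}$(ii)$ and $\cC(G)\le Av_G$ give $1/\cC(G)\ge1/M_G+1/(2Av_G)$. By induction, $\cE(G)+1/v_G\le2/v_G+A'/M_G\le A'/\cC(G)$. The claim follows.

It remains to bound the double sum by $C\cE(Q)$. Pick $u_F\in F$ for each terminal $F$ with $\mu(F)>0$. Let $I_k$ be the $\mu\otimes\mu$-mass of the pairs $F,F'$ of order at most $k$ with $\dist(u_F,u_{F'})\le2^k$. Since $\dist(u_F,u_{F'})\le5\Delta(F,F')$, the double sum is at most $C\sum_k2^{-kd/2}I_k$. The terms with $2^k>t_Q$ add up to at most $C/v_Q\le C\cE(Q)$.

For $2^k\le t_Q$, let $\nu=\sum\mu(F)\delta_{u_F}$, the sum being over terminal $F$ of order at most $k$. Then $\nu(G)=\mu(G)$ for cells $G$ of order $k$. Take $u\in G$ and $u'\in G'$, with $G,G'$ of order $k$, $|u|\le|u'|$ and $\dist(u,u')\le2^k$. Then $u$ descends from $a_{G'}$. So either $G=G'$, or $u$ belongs to the set $G'_\uparrow$ of descendants of $a_{G'}$ at distance less than $2^k$ from it. The sets $G'_\uparrow$ are disjoint, and each one that carries mass lies in a single cell of order $k$. Hence $\sum_{G'}\nu(G'_\uparrow)^2\le\sum_G\nu(G)^2$, and
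\[
I_k\le\sum_G\nu(G)^2+2\sum_{G'}\nu(G')\nu(G'_\uparrow)\le3\sum_{G\text{ of order }k}\mu(G)^2 .\qedhere
\]
\end{proof}

\section{Hitting probabilities}\label{sec:hit}

The cells of a layer have distinct anchors in a common generation $n$. The walks on them are therefore independent given $\cF_n$. We use this through two inequalities. If $J$ counts independent events whose probabilities $h_i$ satisfy $\sum h_i\le Z$, then
\begin{equation}\label{eq:indep}
\bP(J\ge1)\ge\frac{\sum_ih_i}{1+Z},\qquad\bE(J-1)_+\ge\frac{\sum_{i\ne i'}h_ih_{i'}}{2+Z}.
\end{equation}
Both follow from the Cauchy--Schwarz inequality. For the second, use $\bE[J(J-1)]^2\le\bE(J-1)_+\,\bE[J^2(J-1)]$ and $\bE[J^2(J-1)]\le(2+Z)\bE[J(J-1)]$.

\subsection{Upper bound}
Fix $r_0\ge0$. In this subsection $E_Q$ is the event that $|S_u|\le r_0$ for some $u\in Q$, and $H_Q(x)$ is its probability when $S_{a_Q}=x\in V_0$. Note that $H_Q(x)=0$ for $|x|>2t+r_0$. Let $\bP_\pi=\sum_{x\in V_0}\pi(x)\bP_x$. The restriction of $\pi$ to $V_0$ is invariant under $P^2$, so
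\[
m(Q):=\sum_{x\in V_0}\pi(x)H_Q(x)=\bP_\pi(E_Q).
\]
A union bound gives
\begin{equation}\label{eq:union}
m(Q)\le\sum_{Q'}m(Q'),\qquad H_Q\le\sum_{Q'}P^{n(Q')}H_{Q'}\quad\text{with }n(Q')\in\{t/2,t\}.
\end{equation}
Since $d>2$, we can fix $\theta>0$ such that $2^{d/2}\theta>2(1+\theta)$.

\begin{proposition}\label{prop:up}
There are $\alpha>0$ and $C_0\ge1$ such that, for $D$ large enough and $\Lambda=D^{5d+9}$, every cell satisfies
\begin{align}
H_Q(x)&\le C_0\Lambda\,\rho(Q)&&\text{for all }x\in V_0,\label{U1}\\
H_Q(x)&\le\rho(Q)\,e^{-\alpha s^2/t}&&\text{if }s\ge0,\ |x|\ge D(R(Q)+\sqrt t)+s,\label{U2}\\
m(Q)&\le\frac{\Lambda\,\cC(Q)}{1+\theta\rho(Q)}&&\text{if }\cC(Q)\le v.\label{U3}
\end{align}
\end{proposition}

\begin{proof}
We use induction on the order. The constants $c,C$ do not depend on $D$. For order $1$ the bounds hold for large $D$, since $H_Q$ is supported in $B(r_0+4)$. Let $Q$ have order $j\ge2$.

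\smallskip\noindent\emph{Proof of \eqref{U1}.} We may assume that $\rho(Q)<2^{-d/2}$. Then \eqref{U3} applies to every subcell, and $M\le2\cC(Q)$. By \eqref{eq:union}, the symmetry of $p_n$ and Lemma~\ref{lem:hk}$(b)$,
\[
H_Q(x)\le Cv^{-1}\sum_{Q'}m(Q')\le2C\Lambda\rho(Q).
\]
This fixes $C_0$.

\smallskip\noindent\emph{Proof of \eqref{U2}.} Write $R=R(Q)$ and $R'=R(Q')$. We may assume that $|x|\le2t+r_0$, and hence that $R<t$. With $r'=D(R'+\sqrt{t/2})$, the induction hypothesis gives
\[
H_{Q'}(y)\le C_0\Lambda\rho(Q')e^{-2\alpha(|y|-r')_+^2/t}\qquad\text{for all }y\in V_0.
\]
Put $z=|x|-r'$, so that $z\ge s+D(R-R')+D\sqrt t/4$. We distinguish whether or not the walk moves by more than $z/10$ in $n(Q')$ steps. For $\alpha$ small enough, Lemma~\ref{lem:hk}$(b)$ yields $P^{n(Q')}H_{Q'}(x)\le C\Lambda\rho(Q')e^{-\alpha z^2/t}$. Therefore
\[
H_Q(x)\le C\Lambda e^{-\alpha D^2/16}\,e^{-\alpha s^2/t}\sum_{Q'}\rho(Q')\,e^{-\alpha D^2(R-R')^2/t}.
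\]
Since $\Lambda$ is polynomial in $D$, it suffices to bound the last sum by $C\rho(Q)$. If $\rho(Q)\le1/2$, this follows from Lemma~\ref{lem:rec}$(iii)$. Otherwise let $\cA_k=\{Q':(R-R')^2\le kt\}$ for $k\ge1$. If $\cA_k$ is nonempty, \eqref{eq:rec} gives $g(\cA_k)\le\sqrt{kt}$ and $g(\cA_k)\le R<t$. So $\sigma(\cA_k)\le e^k$, and the sum is at most $C\sum_ke^{k-\alpha D^2(k-1)}\le C$.

\smallskip\noindent\emph{Proof of \eqref{U3}.} For any cell $G$ satisfying \eqref{U2} and $\cC(G)\le v_G$, Lemma~\ref{lem:hk}$(a)$ gives
\begin{equation}\label{eq:tail}
\sum_{y\in V_0,\ |y|>2D\sqrt{t_G}}\pi(y)H_G(y)\le CD^d\,\cC(G).
\end{equation}
In particular $m(Q)\le C_1D^dv$ for some constant $C_1$. Put $\delta=2C_1D^d/\Lambda$. If $\rho(Q)\ge\delta$, the right side of \eqref{U3} is at least $\Lambda v\delta/2=C_1D^dv$, and we are done. From now on $\rho(Q)<\delta$. We shall show that the overlaps between subcells pay for the series law.

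Let $L=2^\ell$ be the least power of two with $L\ge(2D/\eta)^2$. For large $D$, every cell inside $Q$ of order at least $j-1-\ell$ has $\rho\le(2L)^{d/2}\delta<2^{-d/2}$. In particular none of them has order $1$, so $j-1-\ell\ge2$. Call a subcell $Q'$ \emph{heavy} if $m(Q')\ge\Lambda\cC(Q')/2$. We claim that a heavy subcell satisfies
\begin{equation}\label{eq:heavy}
H_{Q'}\ge c\Lambda D^{-2d-4}\rho(Q')\qquad\text{on }B_{t/2}.
\end{equation}

To see this, let $G$ run over the cells of order $j-1-\ell$ inside $Q'$. By Lemma~\ref{lem:rec}$(iii)$, $\sum_G\cC(G)\le L\,\cC(Q')$. Hence \eqref{U1} gives
\[
\sum_G\sup H_G\le C\Lambda\delta L^{d/2+1}\le CD^{2d+2}.
\]
Apply the first inequality of \eqref{eq:indep} in each of the at most $L$ layers, average over the layers, and use Lemma~\ref{lem:hk}$(c)$. For $x\in B_{t/2}$ we obtain
\[
H_{Q'}(x)\ge\frac{c}{D^{2d+4}\,v}\sum_G\sum_{y\in B_{t/2}}\pi(y)H_G(y).
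\]
We have $2D\sqrt{t_G}\le\eta\sqrt{t/2}$. By \eqref{eq:union} and \eqref{eq:tail}, the double sum is thus at least $m(Q')-CD^dL\,\cC(Q')\ge\Lambda\cC(Q')/4$. This proves \eqref{eq:heavy}.

Let $Q',Q''$ be distinct heavy subcells in one layer. The positions of their anchors are i.i.d.\ given the position of their last common ancestor. By Jensen's inequality and Lemma~\ref{lem:hk}$(c)$, both lie in $B_{t/2}$ with probability at least $c$ whenever $S_{a_Q}\in B_t$. Hence
\[
\bE_\pi\big[H_{Q'}(S_{a_{Q'}})H_{Q''}(S_{a_{Q''}})\big]\ge c\Lambda^2D^{-4d-8}\,\cC(Q')\cC(Q'')/v .
\]
Let $J_i$ count the heavy subcells $Q'$ in layer $i\in\{1,2\}$ for which $E_{Q'}$ occurs. Then $\ind_{E_Q}\le\sum_{Q'}\ind_{E_{Q'}}-\sum_i(J_i-1)_+$. Moreover $\sum_{Q'}\sup H_{Q'}\le C\Lambda\delta\le CD^d$. The second inequality of \eqref{eq:indep} now gives
\[
m(Q)\le\sum_{Q'}m(Q')-\frac{c\Lambda^2}{D^{5d+8}\,v}\sum_{i=1,2}\ \sum_{\substack{Q'\ne Q''\\ \text{heavy in layer }i}}\cC(Q')\cC(Q'').
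\]
For large $D$ the coefficient of the last sum is at least $2(1+\theta)\Lambda/v$.

The diagonal terms come from the induction hypothesis. Indeed $\rho(Q')=2^{d/2}\cC(Q')/v$ is small, so \eqref{U3} and the choice of $\theta$ give
\[
m(Q')\le\Lambda\big(\cC(Q')-2(1+\theta)\cC(Q')^2/v\big).
\]
Let $M_i$ be the total capacity of the heavy subcells in layer $i$, and let $M_0=M-M_1-M_2$. Then
\[
\frac{m(Q)}\Lambda\le M-\frac{M_0}2-\frac{2(1+\theta)}v(M_1^2+M_2^2)\le M-\frac{M_0}2-\frac{1+\theta}v(M^2-2MM_0).
\]
Since $M/v\le2\delta$ is small, the right side is at most
\[
M-\frac{(1+\theta)M^2}v\le\Big(\frac1M+\frac{1+\theta}v\Big)^{-1}\le\Big(\frac1{\cC(Q)}+\frac\theta v\Big)^{-1},
\]
where the last step is \eqref{eq:rec}. This is \eqref{U3}.
\end{proof}

\subsection{Lower bound}
From now on $r_0=0$, so the target is $o$. The large deviations at two consecutive orders use the same edges of the tree. We therefore treat even and odd orders separately.

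Let $K\ge1$. For $i\in\{0,1\}$ put $R_i(Q)=0$ in order $1$. In order $j\ge2$, let $R_i(Q)$ be the largest of the numbers $R_i(Q')$ and, if $j\equiv i\pmod2$, of the numbers
\[
\min_{Q'\in\cA}R_i(Q')+g(\cA)\qquad\text{with }g(\cA)\ge K\sqrt t .
\]
Clearly $R_i\le R$. We also have
\begin{equation}\label{eq:split}
R(Q)\le R_0(Q)+R_1(Q)+4K\sqrt t .
\end{equation}
Indeed, this is clear if $R(Q)\le\sqrt t$. Otherwise $Q$ has order $j\ge2$ and $R(Q)=\min_\cA R+g(\cA)$ for some $\cA$. If $g(\cA)<K\sqrt t$, use the induction hypothesis and $4/\sqrt2+1\le4$. If not, take $i\equiv j$ and apply the induction hypothesis to a member of $\cA$ that minimizes $R_i$.

Call $Q$ an \emph{$i$-burst} if it has order at least $2$ and $R_i(Q)>\max_{Q'}R_i(Q')$. Its order is then congruent to $i$. Whenever $R_i(Q)>0$, there is an $i$-burst $F$ inside $Q$ with $R_i(F)=R_i(Q)$.

\begin{proposition}\label{prop:low}
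There are $\eps,c_0,c_1\in(0,1)$ such that, for $K$ large enough and $\gamma=c_0K^{-d}$:

$(i)$ if $Q$ is an $i$-burst, then $H_Q\ge1/2$ on $B(\eps R_i(Q))$;

$(ii)$ if $Q$ is full, then $H_Q\ge c_1$ on $B(\eps R(Q)/6)$;

$(iii)$ every cell satisfies $H_Q\ge\gamma\rho(Q)$ on $B_t$.
\end{proposition}

\begin{proof}
We use induction on the order, and prove $(i)$, $(ii)$, $(iii)$ in turn. We take $\eps\le\eta/12$ and $K\ge1/\eps$. The constants $c,C$ depend on neither $\eps$ nor $K$. A cell of order $1$ is neither a burst nor full. It contains a grandchild of its anchor and $B_2=\{o\}$, so $H_Q\ge P^2(o,o)>0$ on $B_2$.

We first record a consequence of $(iii)$. Suppose that it holds for the subcells of a cell $G$, and let $n$ be the generation of the anchors in $\cA_G$. By \eqref{eq:indep} and Lemma~\ref{lem:rec}$(iv)$,
\begin{equation}\label{eq:Y}
\bP(E_G\mid\cF_n)\ge\frac\gamma3Y_G,\qquad Y_G:=\sum_{G'\in\cA_G}\rho(G')\,\ind\{S_{a_{G'}}\in B_{t_G/2}\}.
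\end{equation}

\smallskip\noindent\emph{Proof of $(i)$.} Write $R_i(Q)=r+g$, with $r=\min_\cA R_i\le t$ and $g=g(\cA)\in[K\sqrt t,t]$. In particular $t\ge K^2$. We claim that for $Q'\in\cA$ and $y\in B(\eps r+2\eps g)$,
\begin{equation}\label{eq:ld}
H_{Q'}(y)\ge c\gamma\rho(Q')\,e^{-C\eps^2g^2/t}.
\end{equation}
Note that $|y|\le3\eps t\le\eta t/4$, so Lemma~\ref{lem:hk}$(d)$ applies from $y$ at even times $n\in[t/4,t]$.

Suppose first that $r\ge g$. There is an $i$-burst $F$ inside $Q'$ with $R_i(F)\ge r$, and $F\ne Q'$ by parity. Its anchor lies $n\in[t/4,t]$ generations below $a_{Q'}$. By induction, $H_{Q'}(y)\ge\frac12P_y(X_n\in B(\eps r))$. As $\eps r\ge\sqrt t$, Lemma~\ref{lem:hk}$(d)$ gives \eqref{eq:ld}. If instead $r<g$, then $|y|\le3\eps g$. In that case \eqref{eq:ld} follows by taking expectations in \eqref{eq:Y} with $G=Q'$, and applying Lemma~\ref{lem:hk}$(d)$ to the ball $B_{t/4}$.

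Now fix $\eps$ so that $C\eps^2\le1/2$ in \eqref{eq:ld}. Since $\sigma(\cA)\ge e^{g^2/t}$, the members of $\cA$ in one of the two layers have total weight $\sum\rho(Q')\ge e^{g^2/t}$. Place $a_Q$ at $x\in B(\eps(r+g))$. By Lemma~\ref{lem:hk}$(b)$, each of their anchors falls outside $B(\eps r+2\eps g)$ with probability at most $Ce^{-c\eps^2K^2}\le1/8$. By Markov's inequality, with probability at least $3/4$ the anchors inside this ball carry half of the weight. On that event, \eqref{eq:ld} and conditional independence bound the probability of missing $o$ by $\exp(-c\,c_0K^{-d}e^{K^2/2})$. This is at most $1/3$ for large $K$, so $H_Q(x)\ge1/2$.

\smallskip\noindent\emph{Proof of $(ii)$.} By \eqref{eq:split}, $R_i(Q)\ge R(Q)/6$ for some $i$. So $H_F\ge1/2$ on $B(r)$ for some burst $F$ inside $Q$, where $r=\eps R(Q)/6\in[\sqrt t,\eta t/2]$. Either $F=Q$, or we conclude with Lemma~\ref{lem:hk}$(d)$. The constant $c_1$ does not depend on $K$.

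\smallskip\noindent\emph{Proof of $(iii)$.} We now know that $H_F\ge c$ on $B_{t_F}$ for every terminal $F$ inside $Q$. So assume that $Q$ is not terminal, and place $a_Q$ at $x\in B_t$. For terminal $F$ inside $Q$, let $A_F=E_F\cap\{S_{a_F}\in B_{t_F}\}$. Lemma~\ref{lem:hk}$(a)$ and $(c)$ give $\bP(A_F)\ge cv_F/v$. We claim that
\begin{equation}\label{eq:pair}
\bP(A_F\cap A_{F'})\le C\,\frac{v_Fv_{F'}}{v}\,\Delta(F,F')^{-d/2}.
\end{equation}

Let $w$ be the last common ancestor of $a_F$ and $a_{F'}$. Let $k_0,k_1,k_2$ be its distances to $a_Q$, $a_F$ and $a_{F'}$. The left side of \eqref{eq:pair} is at most
\[
\sum_zP^{k_0}(x,z)\,P_z(X_{k_1}\in B_{t_F})\,P_z(X_{k_2}\in B_{t_{F'}}).
\]
If $k_0<t/4$, then $k_1,k_2\ge t/4$. Lemma~\ref{lem:hk}$(b)$ then bounds the sum by $Cv_Fv_{F'}/v^2$, which suffices because $\Delta(F,F')\le4t$. If $k_0\ge t/4$, then $P^{k_0}(x,z)\le C\pi(z)/v$. By reversibility the sum is at most
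\[
\frac Cv\sum_{y\in B_{t_F}}\sum_{y'\in B_{t_{F'}}}\pi(y)\pi(y')\,p_{k_1+k_2}(y,y').
\]
This double sum is always at most $C\min\{v_F,v_{F'}\}$. When $k_1+k_2\ge\max\{t_F,t_{F'}\}$, it is also at most $Cv_Fv_{F'}(k_1+k_2)^{-d/2}$. This proves \eqref{eq:pair}.

Take $\mu$ from Lemma~\ref{lem:flow} and put $Z=\sum_F\mu(F)\ind_{A_F}/\bP(A_F)$. Then $\bE Z=1$, and \eqref{eq:pair} gives $\bE Z^2\le CK^dv/\cC(Q)$. Hence $H_Q(x)\ge\bP(Z>0)\ge c_0K^{-d}\rho(Q)$, with $c_0$ independent of $K$.
\end{proof}

From here on $D$ and $K$ are fixed, and constants may depend on them.

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
The first estimate is \eqref{U1} together with Proposition~\ref{prop:low}$(iii)$. Summing \eqref{U1} and \eqref{U2} gives $m(Q)\le C\rho(Q)(R(Q)+\sqrt t)^d\le C\,\cC(Q)$. The bound $m(Q)\ge c\,\cC(Q)$ follows by summing Proposition~\ref{prop:low}$(ii)$ if $Q$ is full, and Proposition~\ref{prop:low}$(iii)$ otherwise.
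\end{proof}

\section{Recurrence and transience of the tree-indexed walk}\label{sec:rec}

Note that \eqref{eq:wiener} is equivalent to $\sum_j\rho(W_j)=\infty$.

\subsection{Transience}
Suppose that $\sum_j\rho(W_j)<\infty$, and fix $r_0$. By \eqref{U1} and the Borel--Cantelli lemma, almost surely only finitely many of the finite sets $W_j$ contain a vertex $u$ with $|S_u|\le r_0$. Since $r_0$ is arbitrary, the walk is transient.

\subsection{Recurrence}
Suppose that $\sum_j\rho(W_j)=\infty$. Restrict $j\ge2$ to a parity class along which the series diverges. Write $Y_j=Y_{W_j}$ as in \eqref{eq:Y}, and $w_j=\sum_{Q'\in\cA_{W_j}}\rho(Q')$. Then $Y_j\le w_j$ and $\sum_jw_j=\infty$. The anchors of $\cA_{W_j}$ lie in a generation $n_j\in\{2^{j-1},2^j\}$.

We first show that $\sum_jY_j=\infty$ almost surely. Positions in generation $k$ are within distance $k$ of $o$. So by Lemma~\ref{lem:hk}$(c)$ there is $c_2>0$ such that, for each even $k$, one has $\bE_o[Y_j\mid\cF_k]\ge c_2w_j$ for all large $j$. Let $A$ be an event of positive probability. Choose $k$ and $A'\in\cF_k$ such that $\bP_o(A\triangle A')$ is very small compared with $c_2\bP_o(A)$. Then, for all large $j$,
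\[
\bE_o[Y_j\ind_A]\ge w_j\big(c_2\bP_o(A')-\bP_o(A\triangle A')\big)\ge\tfrac12c_2w_j\bP_o(A).
\]
Thus $\bE_o[\ind_A\sum_jY_j]=\infty$. Consequently no event of the form $\{\sum_jY_j\le b\}$ has positive probability.

By \eqref{eq:Y}, $\sum_j\bP_o(E_{W_j}\mid\cF_{n_j})=\infty$ almost surely. Since $E_{W_j}\in\cF_{n_{j+2}}$, L\'evy's conditional Borel--Cantelli lemma shows that $o$ is almost surely visited infinitely often.

Now let $z\in V$ with $|z|=k\ge1$. Let $T^k$ be the subtree of vertices that have a descendant $k$ generations below them. The $k$-th ancestors of the visits to $o$ form an infinite subset of $T^k$, and their positions are within distance $k$ of $o$. So the $T^k$-walk is not transient, and the series of $T^k$ diverges. By the previous paragraph, the $T^k$-walk visits $o$ infinitely often. After each such visit, a line of $k$ descendants in $T$ follows a geodesic to $z$ with a fixed positive conditional probability. L\'evy's lemma, applied in each residue class of generations modulo $k$, shows that $z$ is visited infinitely often. This proves Theorem~\ref{thm:main}.\qed

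\subsection{Further consequences}

\begin{proof}[Proof of Corollary~\ref{cor}]
$(i)$ By translation invariance, $m(Q)/\pi(o)$ is the expected number of sites of $V_0$ visited by the $T$-walk. Every other visited site is a neighbour of one of these. We conclude with Theorem~\ref{thm:hit}.

$(ii)$ Let $\phi(x)$ be the averaged hitting probability. Let $a_j$ be the mean of $\rho(W_j)$, with $\rho(\emptyset)=0$. Let $b(r)$ be the probability that $R(W_j)\ge r\ge2^{j/2}$ for some $j$. These last two quantities do not depend on the network. On either network, for $x\in V_0$ with $|x|$ large, \eqref{U1} and \eqref{U2} give
\begin{equation}\label{eq:phiup}
\phi(x)\le b(c|x|)+C\sum_ja_je^{-c|x|^2/2^j}.
\end{equation}
Proposition~\ref{prop:low} gives
\begin{equation}\label{eq:philow}
\phi(x)\ge ca_j\ \text{ if }|x|\le\eta2^{j/2},\qquad\phi(x)\ge c\,b(r)\ \text{ if }|x|\le cr.
\end{equation}
For the last bound we use part $(ii)$ of that proposition if $W_j$ is full, and part $(iii)$ otherwise.

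On the first network, \eqref{eq:philow} yields $a_j\le Cf(2^{j/2})$ and $b(r)\le Cf(r)$ for large $j$ and $r$. Then \eqref{eq:phiup} and regular variation give $\phi(x)\le Cf(|x|)$ on the second network.

For the converse, apply \eqref{eq:phiup} on the first network at distance about $Ar$, with $A$ a large constant and $r\to\infty$. By the bound on $a_j$, the terms with $2^{j/2}\notin[\sqrt A\,r,A^2r]$ contribute at most half of the left side. So $b(cAr)$, or one of the boundedly many remaining $a_j$, is at least $c(A)f(r)$. Now use \eqref{eq:philow} on the second network with $|x|=r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:riesz}]
$(i)$ The hypothesis gives $g\le C\sqrt t$, hence $R(Q)\le C\sqrt t$. For large $K$ no cell is full, and Lemma~\ref{lem:flow} gives $\Riesz(Q)\ge c\,\cC(Q)$. Conversely, let $\mu$ be a probability measure on $Q$. By \eqref{eq:rec} and the Cauchy--Schwarz inequality, $1/\cC(Q)\le1/v+\sum_{Q'}\mu(Q')^2/\cC(Q')$. Iterating, $1/\cC(Q)\le C\sum_{G\text{ inside }Q}\mu(G)^2/v_G$. Since $G$ has diameter at most $4t_G$, this is at most a constant times the Riesz energy of $\mu$.

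$(ii)$ Take a ray, and for each $j$ graft a complete binary tree of depth $h_j=\lfloor2^{j/2}\rfloor$ at generation $2^j$. Then $\Riesz(W_j)\le C(2^j+h_j^{d/2})$, so the Riesz series converges. For large $j$, consider the cell $Q$ with $t\in(h_j/4,h_j/2]$ anchored at the $j$-th grafting point. It is inside $W_j$ and has at least $2^{t/2}$ subcells, whose family has $g\ge ct$. Hence $\cC(W_j)\ge ch_j^d\ge c2^{jd/2}$.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:ex}}\label{app}

In cases $(i)$ and $(ii)$, the chain $P^2$ on each parity class has holding probability bounded below. Uniform two-sided Gaussian bounds for it are given by \cite[Theorem~5.1]{HSC93} and \cite{Del99} respectively, and they imply Assumption~\ref{ass}.

In cases $(iii)$ and $(iv)$ we start from published bounds on the continuous time kernel $q_t=\sum_ne^{-t}\frac{t^n}{n!}p_n$. Related discrete time bounds appear in \cite{BH09}, but (L) is needed up to distances of order $n$, so we give the details.

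\emph{Percolation.} By \cite[Theorem~1]{Bar04}, $q_t(x,y)$ is bounded above and below by expressions $c\,t^{-d/2}e^{-c'\|x-y\|_1^2/t}$ for $t\ge N(x)\vee\|x-y\|_1$, where $N(x)$ has a stretched exponential tail. By \cite{AP96}, almost surely for large $n$, one has $\dist(x,y)\le C(\|x-y\|_1+\log^2n)$ for all cluster points with $|x|,|y|\le3n^2$.

\emph{Conductances.} We use \cite[Theorem~1.2, Propositions~2.2 and~3.1, Lemma~2.6]{AH21}. Given $\beta$, if $p$ is large enough there is a stationary field $N(x)$ with $\mathbb P(N(0)>r)\le Cr^{-\beta}$ such that, for $\sqrt t\ge N(x)$,
\begin{equation}\label{eq:q}
\begin{aligned}
q_t(x,y)&\le Ct^{-d/2}e^{-c\dist(x,y)^2/t}&&\text{if }\dist(x,y)\le ct,\\
q_t(x,y)&\ge ct^{-d/2}&&\text{if }\dist(x,y)\le\sqrt t/2 .
\end{aligned}
\end{equation}
By Rosenthal's inequality, we may enlarge $N(x)$ so that each parity class of the ball of radius $r\ge N(x)$ around $x$ has $\pi$-measure $\asymp r^d$.

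In both cases the Borel--Cantelli lemma shows that, almost surely for large $n$, the following hold for all $|x|\le2n^2$: the bound (V), the bound $\pi(x)\ge1/n$, and \eqref{eq:q} for $t\in[n/4,n]$.

\smallskip\noindent\emph{Passage to discrete time.} Write $p_n(x,y)=\int_{[-1,1]}\lambda^n\,d\mu_{xy}(\lambda)$ by the spectral theorem. The graph is bipartite, so $p_n(x,y)=2\int_{(0,1]}\lambda^n\,d\mu_{xy}$ when $\dist(x,y)\equiv n\pmod2$. On $[-1,1]$ one has $|\lambda_+^n-e^{-n(1-\lambda)}|\le\frac Cne^{-n(1-\lambda)/2}$. For such $x,y$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:transfer}
|p_n(x,y)-2q_n(x,y)|\le\frac Cn\sqrt{q_{n/2}(x,x)\,q_{n/2}(y,y)}\le Cn^{-d/2-1}.
\end{equation}
Put $s=\dist(x,y)$. If $s^2\le(2d+4)n\log n$, then (U) follows from \eqref{eq:q} and \eqref{eq:transfer}. Otherwise it follows from the Carne--Varopoulos bound $p_n(x,y)\le2(\pi(x)\pi(y))^{-1/2}e^{-s^2/2n}$, see \cite[Chapter~13]{LP16}. From \eqref{eq:q} and \eqref{eq:transfer} we also get, for $n$ larger than a constant,
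\begin{equation}\label{eq:near}
p_n(x,y)\ge cn^{-d/2}\qquad\text{if }s\le\sqrt n/2\text{ and }s\equiv n\!\!\pmod2 .
\end{equation}

It remains to prove (L) for $\sqrt n/2\le s\le2n/\Gamma$, with $\Gamma$ large. By \eqref{eq:near} at time $n-k$, it suffices to find $k\le n/2$ such that
\begin{equation}\label{eq:goal}
P_x\big(\dist(X_k,y)\le\sqrt n/3\big)\ge ce^{-Cs^2/n}.
\end{equation}

For percolation, the lower bound on $q_{n/4}$ and \eqref{eq:vol}, which uses only (V) and (U), give \eqref{eq:goal} with $k$ replaced by an independent Poisson variable of mean $n/4$. This variable exceeds $n/2$ with probability at most $e^{-cn}$, which is negligible if $\Gamma$ is large. So some $k\le n/2$ works.

For conductances, let $m$ be the largest even integer below $\kappa n^2/s^2$, where $\kappa$ is a small constant. Taking $\Gamma$ large makes $m$ large. Put $\ell=\lfloor\sqrt m/6\rfloor$ and $b=\lceil s/\ell\rceil$. Then $cn\le bm\le n/2$ and $b\le Cs^2/n$. Mark points $z_0=x,z_1,\dots,z_b=y$ along a fixed geodesic, at spacing $\ell$ except possibly for the last one. Let $D_i$ be the set of points of $V_0$ within distance $\ell$ of $z_i$, and put
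\[
\xi_i=-\log\min_{z\in D_{i-1}}P_z(X_m\in D_i).
\]
Then $P_x(X_{bm}\in D_b)\ge\exp(-\sum_i\xi_i)$, so it is enough to show that $\sum_i\xi_i\le Cb$.

If $N\le\ell$ throughout the ball of radius $2\ell$ around $z_i$, then \eqref{eq:near} at time $m$ gives $\xi_i\le C_2$ for a constant $C_2$. In any case, following one path shows that $\xi_i\le m\max\log(\pi(z)/\omega_{z,z'})$, the maximum being over the edges of that ball. Put $q=4d+4$ and $\xi_i'=(\xi_i-C_2)_+$. For $\beta$ large, the Cauchy--Schwarz inequality gives $\|\xi_i'\|_{L^q}\le C/m$.

The variable $\xi_i$ depends only on the conductances within distance $3m$ of $z_i$. Hence the $\xi_i'$ split into $Cm$ families, each made of independent variables. Rosenthal's inequality in each family gives $\|\sum_i(\xi_i'-\mathbb E\xi_i')\|_{L^q}\le C\sqrt{b/m}$. Therefore
\[
\mathbb P\Big(\sum_i\xi_i>Cb\Big)\le C(bm)^{-q/2}\le Cn^{-2d-2}.
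\]
There are at most $Cn^{2d}$ pairs $(x,y)$, and the Borel--Cantelli lemma completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{AH21} S.~Andres and N.~Halberstam. Lower Gaussian heat kernel bounds for the random conductance model in a degenerate ergodic environment. \emph{Stochastic Process. Appl.}, 139:212--228, 2021.
\bibitem{AP96} P.~Antal and A.~Pisztora. On the chemical distance for supercritical Bernoulli percolation. \emph{Ann. Probab.}, 24:1036--1048, 1996.
\bibitem{Aur26} A.~Aurillard. Recurrence and capacity of stable branching random walks. arXiv:2608.30668, 2026.
\bibitem{Bar04} M.~T. Barlow. Random walks on supercritical percolation clusters. \emph{Ann. Probab.}, 32:3024--3084, 2004.
\bibitem{BH09} M.~T. Barlow and B.~M. Hambly. Parabolic Harnack inequality and local limit theorem for percolation clusters. \emph{Electron. J. Probab.}, 14, 2009.
\bibitem{BC12} I.~Benjamini and N.~Curien. Recurrence of the $\Z^d$-valued infinite snake via unimodularity. \emph{Electron. Commun. Probab.}, 17:1--10, 2012.
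\bibitem{BP94} I.~Benjamini and Y.~Peres. Markov chains indexed by trees. \emph{Ann. Probab.}, 22:219--243, 1994.
\bibitem{BP94b} I.~Benjamini and Y.~Peres. Tree-indexed random walks on groups and first passage percolation. \emph{Probab. Theory Related Fields}, 98:91--112, 1994.
\bibitem{BBHK08} N.~Berger, M.~Biskup, C.~E. Hoffman and G.~Kozma. Anomalous heat-kernel decay for random walk among bounded random conductances. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 44:374--392, 2008.
\bibitem{Del99} T.~Delmotte. Parabolic Harnack inequality and estimates of Markov chains on graphs. \emph{Rev. Mat. Iberoamericana}, 15:181--232, 1999.
\bibitem{HSC93} W.~Hebisch and L.~Saloff-Coste. Gaussian estimates for Markov chains and random walks on groups. \emph{Ann. Probab.}, 21:673--709, 1993.
\bibitem{LGL15} J.-F. Le~Gall and S.~Lin. The range of tree-indexed random walk in low dimensions. \emph{Ann. Probab.}, 43:2701--2728, 2015.
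\bibitem{LGL16} J.-F. Le~Gall and S.~Lin. The range of tree-indexed random walk. \emph{J. Inst. Math. Jussieu}, 15:271--317, 2016.
\bibitem{LSS24} A.~Legrand, C.~Sabot and B.~Schapira. Recurrence and transience of the critical random walk snake in random conductances. arXiv:2406.17622, 2024.
\bibitem{Lyo92} R.~Lyons. Random walks, capacity and percolation on trees. \emph{Ann. Probab.}, 20:2043--2088, 1992.
\bibitem{LP16} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.
\bibitem{PP95} R.~Pemantle and Y.~Peres. Galton--Watson trees with the same mean have the same polar sets. \emph{Ann. Probab.}, 23:1102--1124, 1995.
\bibitem{Tal} M.~Talagrand. \emph{Upper and Lower Bounds for Stochastic Processes}. Springer, 2014.
\bibitem{Zhu1} Q.~Zhu. On the critical branching random walk I: branching capacity and visiting probability. arXiv:1611.10324, 2016.
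\bibitem{Zhu3} Q.~Zhu. On the critical branching random walk III: the critical dimension. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 57, 2021.
\end{thebibliography}

\end{document}
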